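\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Var}{Var}

\title{Hamiltonicity of sparse pseudorandom hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular $k$-uniform hypergraph on $n$ vertices with spectral gap $\gamma$ has a tight Hamilton cycle, provided that $n$ is large and each $(k-1)$-set lying in an edge lies in at least $(\gamma^{-1}\log n)^{C(k)}$ edges. In particular, regular two-sided high-dimensional expanders of polylogarithmic codegree are Hamiltonian. Two applications follow. First, the Dirac-type theorem for tight cycles holds in random hypergraphs of density $(\log n)^{O(1)}/n$; it was known for density $n^{-1+\eps}$. Second, an $(n,d,\lambda)$-graph with $\lambda\le\eps(d/n)^{r+1/2}n$ contains the $r$th power of a Hamilton cycle, and we show that the exponent $r+1/2$ is optimal for squares and cubes.
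\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A \emph{tight Hamilton cycle} in a $k$-uniform hypergraph, or \emph{$k$-graph}, is a cyclic ordering of the vertices in which any $k$ consecutive vertices form an edge. Such cycles are well understood in dense and in random hypergraphs. R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} extended Dirac's theorem by showing that minimum codegree $(1/2+o(1))n$ forces one. Dudek and Frieze \cite{DF} showed that they appear in the random $k$-graph $G^{(k)}(n,p)$ when $p$ is about $1/n$. This paper concerns hypergraphs that are sparse and deterministic.

For graphs, the standard hypothesis in this setting is spectral. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices, $d\ge1$, whose nontrivial eigenvalues lie in $[-\lambda,\lambda]$. Krivelevich and Sudakov \cite{KS} conjectured that it is Hamiltonian once $\lambda/d$ is below a small constant. Glock, Munh\'a Correia and Sudakov \cite{GMS} proved this for polynomial $d$, Ferber, Han, Mao and Vershynin \cite{FHMV} for $d\ge\log^6n$, and Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} in full. Brada\v c and Janzer \cite{BJ} then showed that $\lambda\le(1-\gamma)d$ suffices if $d\ge(\gamma^{-1}\log n)^C$. M\"uyesser \cite{Mu} gave a shorter proof with better exponents.

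Much less is known for $k\ge3$. Lenz, Mubayi and Mycroft \cite{LMM} proved that evenly distributed edges, together with a degree condition, force a \emph{loose} Hamilton cycle in a dense $k$-graph, but need not force a tight one. H\`an, Han and Morris \cite{HHM} extended the result on loose cycles to sparse $k$-graphs. Frieze, Krivelevich and Loh \cite{FKL} found tight cycles under counting conditions that require polynomial codegrees. We know of no earlier spectral criterion for tight Hamilton cycles in sparse hypergraphs.

We use the following spectral gap. A \emph{block} of a nonempty $k$-graph $H$ is an ordered edge $x=(x_1,\dots,x_k)$. Give the blocks the uniform measure, and let $E_i$ be the conditional expectation given all coordinates except the $i$th. The \emph{spectral gap} of $H$ is the largest $\gamma$ such that
\begin{equation}\label{eq:gap}
\sum_{i=1}^k\|F-E_iF\|^2\ge\gamma\Var F
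\end{equation}
for all real functions $F$ on blocks. Up to a factor $k$, this is the gap of the random walk that repeatedly resamples one vertex of an ordered edge. For a regular graph it equals $1-\lambda/d$, with the least admissible $\lambda$. The \emph{minimum positive codegree} $\delta^+(H)$ is the least number of edges containing a $(k-1)$-set that lies in some edge.

\begin{thm}\label{thm:main}
For every $k\ge2$ there is $C$ such that the following holds for all sufficiently large $n$. Every regular $k$-graph $H$ on $n$ vertices with spectral gap at least $\gamma>0$ and $\delta^+(H)\ge(\gamma^{-1}\log n)^C$ has a tight Hamilton cycle.
\end{thm}

Here regularity refers only to vertex degrees, and $\gamma$ may depend on $n$. Most $(k-1)$-sets may lie in no edge, and $H$ may have as few as $n(\log n)^{O(1)}$ edges. The case $k=2$ is the theorem of Brada\v c and Janzer. Our proof gives $C=O(k^2)$. It does not decide whether a large constant codegree suffices when $\gamma$ is fixed.

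The gap can be certified locally. Let $S$ be a set of at most $k-2$ vertices, possibly empty, that lies in an edge. Its \emph{link} is the weighted graph, without isolated vertices, in which a pair $uv$ disjoint from $S$ has weight equal to the number of edges containing $S\cup\{u,v\}$. As in \cite{DK}, $H$ is a \emph{two-sided $\lambda$-high-dimensional expander} if the normalized adjacency matrix of every link has second singular value at most $\lambda$. Lemma~\ref{lem:links} gives the following consequence.

\begin{cor}\label{cor:hdx}
For every $k\ge2$ there is $C$ such that, for large $n$ and any $\theta\in(0,1]$, every regular two-sided $(1-\theta)$-high-dimensional expander $H$ of uniformity $k$ on $n$ vertices with $\delta^+(H)\ge(\theta^{-1}\log n)^C$ has a tight Hamilton cycle.
\end{cor}

Our first application is to local resilience. Lee and Sudakov \cite{LS} proved that Dirac's theorem holds in $G(n,p)$ for $p\gg\log n/n$. Allen, Parczyk and Pfenninger \cite{APP} proved the analogue for tight cycles when $p\ge n^{-1+\eps}$. We come within a polylogarithmic factor of the threshold.

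\begin{thm}\label{thm:res}
For every $k\ge3$ there is $C$ such that the following holds for every fixed $\eps>0$ and $p\ge(\log n)^C/n$. With probability $1-o(1)$, every spanning subhypergraph of $G^{(k)}(n,p)$ in which each $(k-1)$-set lies in at least $(1/2+\eps)pn$ edges has a tight Hamilton cycle.
\end{thm}

The second application returns to $(n,d,\lambda)$-graphs; write $p=d/n$. The $r$th power of a Hamilton cycle is a tight Hamilton cycle in the hypergraph of $(r+1)$-cliques. Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP} found it when $\lambda\le\eps p^{5/2}n$ for $r=2$, and when $\lambda\le\eps p^{3r/2}n$ for $r\ge3$. Morris \cite{Mo} showed that $\lambda\le\eps p^rn$ suffices for a $K_{r+1}$-factor.

\begin{thm}\label{thm:powers}
For all $r\ge2$ and $\delta>0$ there is $\eps>0$ such that the following holds for every $(n,d,\lambda)$-graph $G$ with $n$ large.
\begin{enumerate}[label=(\alph*)]
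\item If $\lambda\le\eps p^{r+1/2}n$, then $G$ contains the $r$th power of a Hamilton cycle.
\item If $\lambda\le\eps p^rn$, then $G$ contains the $r$th power of a cycle on at least $(1-\delta)n$ vertices, and of a Hamilton cycle if $G$ is vertex-transitive.
\end{enumerate}
\end{thm}

In view of \cite{Mo} and part (b), one might expect the extra factor $p^{1/2}$ in (a) to be removable. In fact it is necessary.

\begin{thm}\label{thm:sharp}
For $r\in\{2,3\}$ there are arbitrarily large $(n,d,\lambda)$-graphs with $p=\Theta(n^{-1/(2r)})$ and $\lambda=O(\sqrt d)=O(p^{r+1/2}n)$ that do not contain the $r$th power of a Hamilton cycle.
\end{thm}

The construction starts from the optimally pseudorandom triangle-free graphs of Alon \cite{Al} and $K_4$-free graphs of Han, Ihringer and Van Maldeghem \cite{HIV}. It works for every $r$ for which the analogous $K_{r+1}$-free graphs exist.

Section~\ref{s:outline} outlines the argument. Section~\ref{s:measures} introduces weighted hypergraphs, and Section~\ref{s:random} shows that the spectral gap survives random sampling of vertices. Sections~\ref{s:cover} and~\ref{s:connect} contain the covering and connecting lemmas. In Section~\ref{s:main} we prove a weighted, almost regular version of Theorem~\ref{thm:main}, and in Section~\ref{s:appl} we prove Theorems~\ref{thm:res}--\ref{thm:sharp}. The standard tools that we quote are stated in the Appendix.

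\subsection{Notation}
Throughout, $H$ is a $k$-graph on an $n$-set $V$. A \emph{tight walk} is a sequence of at least $k$ vertices in which any $k$ consecutive ones form an edge. It is a \emph{tight path} if no vertex repeats. Juxtaposition denotes concatenation, and $\bar x$ is the reverse of $x$. For a function $f$ and a set $X$ we write $f(X)=\sum_{x\in X}f(x)$, and we abbreviate $S\cup\{v\}$ to $S+v$. In a graph, $e(X,Y)$ counts ordered adjacent pairs in $X\times Y$. We write $a=b\pm c$ for $|a-b|\le c$. A \emph{$\rho$-random} set contains each vertex independently with probability $\rho$. Until Section~\ref{s:appl}, implicit constants depend only on $k$.

\section{Proof outline}\label{s:outline}

We use absorption \cite{RRS} with a reservoir \cite{ABKP}, in the order used for graphs in \cite{CJMM,BJ}. We choose a random set $R$ and build a tight path that can take in any subset of $R$. We cover the other vertices by few paths, join all the paths through $R$, and absorb what remains of $R$. The absorbers are ladders of the kind used by Montgomery \cite{Mon} and by Nenadov and \v Skori\'c \cite{NS}. Following Brada\v c and Janzer \cite{BJ}, we build them from random walks conditioned on their endpoints. Random tight walks guided by edge weights appear in \cite{GGJKO}.

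Three points need new arguments. First, the reservoir must be tightly connected. For graphs, matrix concentration shows that random induced subgraphs inherit a spectral gap \cite{FHMV,Mu}. Our states are blocks, which do not survive independently. We therefore sample one coordinate at a time. The left side of \eqref{eq:gap} then becomes a sum of small independent positive semidefinite forms (Theorem~\ref{thm:random}).

Second, the absorbers occupy many more vertices than $R$, so deleting them creates more irregularity than $R$ can repair. In \cite{BJ} this is avoided by controlling their distribution very precisely. We only bound it from above, and then restore exact regularity with a flow (Lemma~\ref{lem:flow}).

Third, the continuation of a tight path depends on its last $k-1$ vertices jointly, so it is not enough to spread out the end vertices. We measure the congestion of a family of blocks by test functions built from the walk itself. Both the covering and the connecting lemma control these functions.

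\section{Edge measures}\label{s:measures}

\begin{defi}
An \emph{edge measure} is a probability measure $\nu$ on the blocks of $H$, with support denoted by $\Omega(\nu)$. Its operators $E_i$ and its \emph{gap} are defined as in \eqref{eq:gap}, in $L^2(\nu)$. A \emph{conditional law} of $\nu$ is the law of one coordinate given values of all the others. The measure is \emph{$D$-spread} if $q(v)\le1/D$ for all conditional laws $q$ and all $v\in V$. A set $A\subseteq V$ is \emph{$\alpha$-thin} if $q(A)\le\alpha$ for all conditional laws $q$. The measure is \emph{symmetric} if it is invariant under permutations of the coordinates.
\end{defi}

Functions of a single coordinate show that gaps are at most $1$. We will use two further facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The law of a coordinate given any subset of the others is a mixture of conditional laws. It therefore obeys any bound on $q(A)$ that holds for all conditional laws $q$.
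\item\label{F2} If $\Omega(\nu')=\Omega(\nu)$ and $\nu'/\nu$ takes values in an interval $[a,\kappa a]$, then passing from $\nu$ to $\nu'$ loses at most a factor $\kappa$ in the gap and in the spread. Indeed, $\Var F$ and $\|F-E_iF\|^2$ are minima of $\|F-g\|^2$ over classes of $g$ that do not depend on the measure.
\end{enumerate}

\subsection{Random tight walks}
Let $\mu$ be symmetric. Write $\pi$ for the law of $k-1$ of its coordinates, and $q_\sigma$ for the conditional law given that these equal $\sigma$. The \emph{stationary walk} $w_1\dots w_L$ starts with a block of law $\mu$ and draws each further vertex from $q_\sigma$, where $\sigma$ consists of the preceding $k-1$ vertices. Any $k$ consecutive vertices have law $\mu$, and the reversed walk has the same law as the walk. Given one vertex $w_j$, we can reveal the rest of a window of length $k$ around it and then proceed outwards. In this order, \emph{every other vertex is drawn from a mixture of conditional laws}.

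For any edge measure $\nu$, put $K=E_1E_2\cdots E_k$. This is the Markov kernel that resamples the coordinates $1,\dots,k$ in turn. So $xy$ is a tight walk whenever $K(x,y)>0$, or equivalently $K^*(y,x)>0$, where $K^*=E_k\cdots E_1$. We call $K$ and $K^*$ \emph{sweeps}. If $\nu$ is symmetric, let $(Jf)(x)=f(\bar x)$. Then $K^*=JKJ$, and we also call the self-adjoint kernels $KJ$ and $JK$ sweeps. Every sweep preserves $\nu$, and draws the vertices of the new block one at a time from conditional laws.

\begin{lem}\label{lem:mix}
If $\nu$ has gap at least $\gamma$, then every sweep $M$ satisfies
\[
\left|\frac{M^t(x,y)}{\nu(y)}-1\right|\le\frac{e^{-\gamma t/(2k^2)}}{\sqrt{\nu(x)\nu(y)}}\qquad\text{for all }x,y\in\Omega(\nu).
\]
\end{lem}

\begin{proof}
Let $F_0$ have mean $0$ and norm $1$, and put $F_j=E_jF_{j-1}$. By Pythagoras, $s:=1-\|K^*F_0\|^2=\sum_j\|F_j-F_{j-1}\|^2$. As $F_j$ is in the range of $E_j$, we have $\|F_0-E_jF_0\|^2\le\|F_0-F_j\|^2\le ks$. Hence $\gamma\le k^2s$. So $K^*$, and with it every sweep, has norm at most $(1-\gamma/k^2)^{1/2}$ on functions of mean $0$. Apply this to the centered indicators of $x$ and $y$.
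\end{proof}

\subsection{From links to the spectral gap}
The next lemma is a version for ordered edges of the local-to-global principle; compare \cite{DK,AL}.

\begin{lem}\label{lem:links}
A two-sided $(1-\theta)$-high-dimensional expander has spectral gap at least $(\theta/2)^{k-1}$.
\end{lem}

\begin{proof}
Fix $F$. For $I\subseteq[k]$, let $E_I$ be the conditional expectation given the coordinates outside $I$, and let $a_I=\|F-E_IF\|^2$. Take distinct $i,j\in I$ and put $g=E_{I-i}F-E_IF$ and $h=E_{I-j}F-E_IF$. Given the coordinates outside $I$, these are mean-zero functions of $x_i$ and of $x_j$, and $(x_i,x_j)$ is a random edge of a link, chosen according to weight. Hence $\langle g,h\rangle\le(1-\theta)\|g\|\|h\|$. For $s=\|g\|^2+\|h\|^2$ we obtain
\[
s=\langle F-E_IF,g+h\rangle\le\sqrt{a_I(2-\theta)s}.
\]
So $s\le(2-\theta)a_I$. Since $s=2a_I-a_{I-i}-a_{I-j}$, this says $\theta a_I\le a_{I-i}+a_{I-j}$. By induction, $\Var F=a_{[k]}\le(2/\theta)^{k-1}\max_ia_{\{i\}}$.
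\end{proof}

\subsection{Almost regular expanders}

\begin{lem}\label{lem:flow}
Let $\mu$ be symmetric with gap at least $\gamma$, and let $\alpha=\gamma/(32k^2)$. Suppose that $\mu(x_1=v)=(1\pm\alpha)/n$ for all $v$, and let $W=V\setminus A$ for an $\alpha$-thin set $A$. Then there is a symmetric edge measure $\mu'$ with support $\Omega(\mu)\cap W^k$ whose marginals are uniform on $W$, and which satisfies $\mu/2\le\mu'\le2\mu$ on its support.
\end{lem}

\begin{proof}
For $v\in W$ put $m(v)=\mu(x_1=v,\ x\in W^k)$. By \ref{F1}, $(1-k\alpha)/n\le m(v)\le(1+\alpha)/n$. Let $m_0$ be the average of $m$ on $W$ and $b(v)=m_0-m(v)$. Then $|b(v)|\le2k\alpha/n$.

Form a network on $W$ as follows. For each $\sigma\in W^{k-1}$ with $\pi(\sigma)>0$, join each two vertices $u,v\in W$ by an edge labelled $\sigma$ of capacity $\pi(\sigma)q_\sigma(u)q_\sigma(v)/(4k)$. Let $S\subseteq W$ with $|S|\le|W|/2$. Applying \eqref{eq:gap} to the indicator of $x_1\in S$ gives
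\[
\sum_\sigma\sum_{u\in S}\sum_{v\in V\setminus S}\pi(\sigma)q_\sigma(u)q_\sigma(v)\ge\frac{\gamma|S|}{3n}.
\]
By \ref{F1}, the terms in which $\sigma$ meets $A$ or $v\in A$ contribute at most $k\alpha\,\mu(x_1\in S)\le2k\alpha|S|/n$. So the cut between $S$ and $W\setminus S$ has capacity at least $\gamma|S|/(16kn)=2k\alpha|S|/n\ge|b(S)|$. By the max-flow min-cut theorem, some flow has net inflow $b(v)$ at every $v\in W$.

Let $\tau(v,\sigma)$ be the net inflow at $v$ along edges labelled $\sigma$. This is a signed measure on blocks with $|\tau|\le\mu/(4k)$. Its first marginal is $b$, and its other marginals vanish because $\sum_v\tau(v,\sigma)=0$. Let $\tau'$ be its average over all permutations of the coordinates. Then $\mu|_{W^k}+k\tau'$ is symmetric, has constant marginals $m_0$, and lies between $3\mu/4$ and $5\mu/4$ on $W^k$. Its total mass lies in $[1-k\alpha,1]$, so normalizing gives $\mu'$.
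\end{proof}

\section{Random subhypergraphs of expanders}\label{s:random}

The following theorem plays the role that the result on random induced subgraphs plays in \cite{FHMV}.

\begin{thm}\label{thm:random}
For every $k$ there is $C_0$ with the following property. Let $\mu$ be a $D$-spread edge measure with gap at least $\gamma$, and let $R_1,\dots,R_k$ be independent $\rho$-random sets, where $\rho\gamma D\ge C_0\log n$. With probability at least $1-1/n$:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $q(R_i)=(1\pm1/2)\rho$ for every $i$ and every conditional law $q$ of $\mu$;
\item\label{R2} $\mu(\,\cdot\mid R_1\times\dots\times R_k)$ is $(\rho D/2)$-spread and has gap at least $\gamma/(7k)^k$.
\end{enumerate}
\end{thm}

\begin{proof}
Property \ref{R1} follows from Theorem~\ref{thm:freedman} and a union bound, and it implies the claim about spread. To bound the gap, we condition on $x_i\in R_i$ for one $i$ at a time and show that each step loses at most a factor $7k$. Before step $i$, the conditional laws of coordinate $i$ are still conditional laws of $\mu$. We use nothing else about the current measure $\nu$, so we may suppose that $i=1$. Let $\nu$ have gap at least $\gamma'$, where $\gamma/(7k)^k\le\gamma'\le1$.

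Let $\pi$ be the law of $(x_2,\dots,x_k)$ under $\nu$. For a function $g$ of these coordinates and $v\in V$, put
\[
Q_v(g)=\sum_{j=2}^k\E_\nu\big[\one_{x_1=v}(g-E_jg)^2\big].
\]
For $j\ge2$, the projection $E_j$ commutes with multiplication by $\one_{x_1=v}$. Also $E_1g=g$. Hence
\[
0\le Q_v(g)\le k\,\E_\nu[\one_{x_1=v}\,g^2]\le\frac kD\,\E_\pi g^2,\qquad\sum_vQ_v(g)\ge\gamma'\Var_\pi g.
\]
Put $\xi_v=\one_{v\in R_1}/\rho$. Apply Theorem~\ref{thm:matrix} to the forms $\xi_vQ_v$ on the mean-zero subspace of $L^2(\pi)$. Except with probability $n^ke^{-\rho\gamma'D/(8k)}$, we get
\begin{equation}\label{eq:forms}
\sum_v\xi_vQ_v(g)\ge\frac{\gamma'}2\Var_\pi g\qquad\text{for all }g.
\end{equation}

Assume \eqref{eq:forms} and \ref{R1}. From now on, norms refer to the unnormalized new measure $\xi_{x_1}\nu(x)$. Its marginal on $(x_2,\dots,x_k)$ lies between $\pi/2$ and $3\pi/2$, and its projections $E_j'$ agree with $E_j$ for $j\ge2$. Given a function $F$ on its support, let $s=\sum_j\|F-E_j'F\|^2$ and $g=E_1'F$. Then
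\[
\sum_v\xi_vQ_v(g)=\sum_{j\ge2}\|g-E_j'g\|^2\le\sum_{j\ge2}\big(2\|F-E_j'F\|^2+2\|F-g\|^2\big)\le2ks.
\]
Therefore
\[
\|F-\E_\pi g\|^2=\|F-g\|^2+\|g-\E_\pi g\|^2\le s+\tfrac32\Var_\pi g\le\frac{7k}{\gamma'}\,s,
\]
and the new gap is at least $\gamma'/(7k)$.
\end{proof}

\section{Covering by long paths}\label{s:cover}

The next lemma needs regularity but no expansion.

\begin{lem}\label{lem:cover}
Let $\eta>0$ be small enough in terms of $k$, let $D\ge\eta^{-16k}$, and let $N^k\le e^{1/\eta}$. Let $\mu$ be a symmetric $D$-spread edge measure whose marginals are uniform on an $N$-set $W$. Suppose we are given at most $e^{1/\eta}$ functions $\phi\colon\Omega(\mu)\to[0,1/D]$ with $\E_\mu\phi\le1/N$, and at most $e^{1/\eta}$ functions $\psi\colon W\to[0,1/D]$ with $\psi(W)\le1$. Then $W$ can be partitioned into a set $U$ and tight paths so that $\psi(U)\le2\eta$ for each $\psi$, and each $\phi$ has sum at most $\eta$ over the first and last blocks of the paths.
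\end{lem}

\begin{proof}
By \ref{F1}, $N\ge D$. Add a nonnegative constant to each $\psi$ to make it a probability measure on $W$; its atoms are then at most $2/D$. Let $\mathcal Q$ consist of these measures and the conditional laws of $\mu$. Put
\[
L=\lceil\eta^{-k-2}\rceil,\qquad h=L/N,\qquad u_i=1-ih,\qquad\delta_i=\eta^{5k+1}u_i^{-5k}.
\]
Let $m$ be the largest integer with $u_m\ge\eta$, so that $\delta_i\le\eta$ for $i\le m$.

Start with $U_0=W$. Call $U_i$ \emph{typical} if $q(U_i)=(1\pm\delta_i)u_i$ for all $q\in\mathcal Q$. As long as $i<m$ and $U_i$ is typical, let $P_i$ be the stationary walk with $L$ vertices for $\mu_i=\mu(\,\cdot\mid U_i^k)$, conditioned to be a path. Put $U_{i+1}=U_i\setminus V(P_i)$.

\medskip
\emph{One step.} By \ref{F1}, $\mu(U_i^k)=((1\pm\delta_i)u_i)^k$, and $\mu(x_1=v,\ x\in U_i^k)=((1\pm\delta_i)u_i)^{k-1}/N$ for $v\in U_i$. So the marginals of $\mu_i$ are $(1\pm3k\delta_i)/(u_iN)$ on $U_i$. Moreover $\mu_i$ is $(\eta D/2)$-spread. Hence its stationary walk repeats a vertex with probability at most $L^2/(\eta D)\le\eta\delta_0$, even given the vertex in any one position. It follows that, given the past,
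\begin{equation}\label{eq:step}
\PP[v\in V(P_i)]=(1\pm4k\delta_i)h/u_i\qquad\text{for all }v\in U_i,
\end{equation}
and the laws of the first and last blocks of $P_i$ are at most $2\mu_i\le3\eta^{-k}\mu$.

\medskip
\emph{Typicality.} Fix $q\in\mathcal Q$ and put $Y_i=q(U_i)/u_i$, so that $Y_0=1$. By \eqref{eq:step}, the conditional mean of $Y_{i+1}-Y_i$ has absolute value at most
\[
4k\delta_ihY_i/u_{i+1}\le5k\delta_ih/u_i\le\delta_{i+1}-\delta_i.
\]
So $|Y_i-1|\le\delta_i$ as long as the martingale part of $Y$ stays within $\delta_0$ of zero. Up to sign, its increments are the centered variables $q(V(P_i))/u_{i+1}$. Before centering, these lie in $[0,b]$ with $b=2L/(\eta D)$ and have conditional mean at most $2h/\eta$. The conditional variances thus sum to at most $2b/\eta$. By Theorem~\ref{thm:freedman}, the failure probability is at most $2\exp(-\delta_0^2\eta/(5b))\le\exp(-\eta^{-2})$.

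\medskip
\emph{End blocks.} Fix $\phi$. Each path contributes at most $2/D$ to its sum, and the conditional means of the contributions total at most $(N/L)\cdot6\eta^{-k}/N\le6\eta^2$. By Theorem~\ref{thm:freedman}, the sum exceeds $\eta$ with probability at most $\exp(-\eta^{-2})$.

\medskip
With positive probability none of these at most $3e^{1/\eta}$ failures occurs. Then $U=U_m$ is typical, and $\psi(U)\le(1+\eta)(\eta+h)\le2\eta$.
\end{proof}

\section{Connecting blocks}\label{s:connect}

In this section $n$ is large, $\gamma\in(0,1]$, and
\begin{equation}\label{eq:param}
\Lambda=\gamma^{-1}\log n,\qquad D\ge\Lambda^{512k(k+1)},\qquad\rho=\Lambda^{-8},\qquad T=\lceil\Lambda^2\rceil,\qquad\ell=4T-1.
\end{equation}
An edge measure is \emph{admissible} if it is $\sqrt D$-spread, its gap is at least $\gamma/\sqrt{\log n}$, and its atoms are at least $n^{-3k}$. Fix an admissible $\nu$; all blocks in this section belong to $\Omega(\nu)$. By Lemma~\ref{lem:mix}, every sweep $M$ satisfies
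\begin{equation}\label{eq:mixed}
M^t(x,y)=(1\pm1/2)\nu(y)\qquad\text{for all }t\ge T.
\end{equation}

\begin{defi}
Let $h_v(x)$ be the indicator that the block $x$ contains $v$. A \emph{test of depth $j\ge0$} is a function $M_1\cdots M_jh_v$, where the $M_i$ are sweeps. A family $X$ of pairwise vertex-disjoint blocks is \emph{$(a,t)$-sparse} if its vertex set $V(X)$ is $a$-thin and $f(X)\le a$ for every test $f$ of depth between $1$ and $t$.
\end{defi}

Tests of positive depth take values in $[0,k/\sqrt D]$. The tests of depth at most $2\ell$ and the conditional laws together number at most $n4^{2\ell+1}+kn^k\le e^{\Lambda^3}$. If $\nu$ is symmetric, then $J$ maps tests to tests of the same depth. In that case, reversing some blocks of an $(a,t)$-sparse family gives a $(2a,t)$-sparse family.

\begin{lem}\label{lem:pack}
Let $\rho\le a\le1/(8k\ell)$ and $0\le t\le2\ell$. Let $S_1,\dots,S_m$ be random families, each consisting of at most $\ell$ disjoint blocks. Suppose that $\sum_i\E f(S_i)\le a$ for every test $f$ of depth between $0$ and $t$. Then the $S_i$ have pairwise vertex-disjoint outcomes whose union is $(5a,t)$-sparse.
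\end{lem}

\begin{proof}
Sample the $S_i$ independently. For $i\ne j$ and $v\in V$, call the event $v\in V(S_i)\cap V(S_j)$ bad, and give it weight twice its probability. By the hypothesis for depth $0$, the bad events involving a given $i$ have total weight at most $2k\ell a\le1/4$. So Theorem~\ref{thm:lll} applies. Write $\E'$ for expectation given that no bad event occurs. The theorem gives $\E'Z\le(4/3)^{|I|}\E Z$ for each nonnegative function $Z$ of $(S_i)_{i\in I}$.

Let $g(S)$ be either $f(S)$ for a test $f$ of depth between $1$ and $t$, or $q(V(S))=\sum_vq(v)h_v(S)$ for a conditional law $q$. In both cases $\sum_i\E g(S_i)\le a$ and $g(S_i)\le k\ell/\sqrt D\le a/\Lambda^3$. For $y_i=\Lambda^3g(S_i)/a\in[0,1]$, expanding the product gives
\[
\E'e^{\sum_iy_i}\le\E'\prod_i(1+2y_i)\le\prod_i(1+3\E y_i)\le e^{3\Lambda^3}.
\]
So $\sum_ig(S_i)>5a$ has conditional probability at most $e^{-2\Lambda^3}$. A union bound over $g$ finishes the proof.
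\end{proof}

An \emph{$M$-walk of length $\ell$} is a sequence of blocks $z_0,\dots,z_\ell$ with $M(z_{j-1},z_j)>0$ for all $j$.

\begin{lem}\label{lem:link}
Let $\rho\le a\le\Lambda^{-5}$ and $0\le t\le\ell$. Let $M$ be a sweep, $B$ an $a$-thin set, and $X$ an $(a,t+\ell)$-sparse family. Let $(x^i,y^i)$ be pairs of members of $X$, with no member used twice. Then there are $M$-walks of length $\ell$ from $x^i$ to $y^i$ whose interior blocks are disjoint from each other and from $B\cup V(X)$, and form together with $X$ a $(41\ell a,t)$-sparse family.
\end{lem}

\begin{proof}
For a pair $(x,y)$, let $z_0,\dots,z_\ell$ be the Markov chain with kernel $M$ started at $x$ and conditioned to end at $y$. Let $0\le s<s'\le\ell$ with $s'-s\ge T$. Compare the joint law of $(z_0,\dots,z_s)$ and $(z_\ell,z_{\ell-1},\dots,z_{s'})$ with that of two independent unconditioned chains, one with kernel $M$ from $x$ and one with kernel $M^*$ from $y$. By \eqref{eq:mixed}, the density of the first law with respect to the second is
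\begin{equation}\label{eq:bridge}
\frac{M^{s'-s}(z_s,z_{s'})}{\nu(z_{s'})}\cdot\frac{\nu(y)}{M^\ell(x,y)}\le3.
\end{equation}

Since $\ell\ge3T$, any two indices lie outside some such interval $(s,s')$. In the unconditioned chains, each new vertex is drawn from a conditional law. So two given vertex positions in interior blocks coincide with probability at most $3/\sqrt D$, and a given one lies in $B\cup V(X)$ with probability at most $6a$. The probability that any of this happens is $O(\ell^2/\sqrt D+\ell a)=o(1)$. We condition on it not happening.

Let $f$ be a test of depth at most $t$, and let $0<j<\ell$. By \eqref{eq:bridge}, with $(s,s')=(j,\ell)$ or $(0,j)$,
\[
\E f(z_j)\le4(M^jf)(x)+4((M^*)^{\ell-j}f)(y).
\]
The functions on the right are tests of depth between $1$ and $t+\ell$. The sum over all $j$ and all pairs is therefore at most $8\ell a$. Now apply Lemma~\ref{lem:pack}, with $8\ell a$ in place of $a$, to the families of interior blocks.
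\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

Theorem~\ref{thm:main} is the case of the uniform measure in the following statement.

\begin{thm}\label{thm:general}
Let $k\ge2$, let $C=1024k(k+1)$, and let $n$ be large in terms of $k$. Suppose that $H$ has a symmetric edge measure $\mu$ with gap at least $\gamma>0$ that is $(\gamma^{-1}\log n)^C$-spread, has all atoms at least $n^{-2k}$, and satisfies $\mu(x_1=v)=(1\pm\gamma/(32k^2))/n$ for all $v$. Then $H$ has a tight Hamilton cycle.
\end{thm}

The proof occupies the rest of this section. Apply Lemma~\ref{lem:flow} with $A=\emptyset$, use \ref{F2}, and rename $\gamma/4$ as $\gamma$. We may then assume, with parameters as in \eqref{eq:param}, that $\mu$ is admissible and $D$-spread, has gap at least $\gamma$, and has uniform marginals. The symbol $K$ always refers to $\mu$.

A \emph{piece} is a tight path or a single vertex. Each piece $P$ has a random \emph{extension} $(x_P,y_P)$, a pair of blocks such that $x_PPy_P$ is a tight walk. If $P$ is a path with first block $x$ and last block $y$, we take independent $x_P\sim K^*(x,\cdot)$ and $y_P\sim K(y,\cdot)$. If $P$ is a vertex $v$, we let $x_vvy_v$ be the stationary walk with $2k+1$ vertices, conditioned on its middle vertex. In both cases the $2k$ new vertices can be drawn one at a time from mixtures of conditional laws. For a function $f$ on $\Omega(\mu)$, put $\hat f(P)=\E[f(x_P)+f(y_P)]$. As the marginals are uniform,
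\begin{equation}\label{eq:hat}
\sum_{v\in V}\hat f(v)=2n\,\E_\mu f.
\end{equation}

\subsection{Choosing the reservoir}
Let $R_1,\dots,R_k$ be independent $\rho$-random sets, and let $R$ be their union. Every test $f$ of $\mu$ has $\E_\mu f=k/n$ and $\hat f(v)\le2k/\sqrt D$ for all $v$. By \eqref{eq:hat}, Theorem~\ref{thm:freedman} and a union bound, with probability $1-o(1)$ we have
\begin{equation}\label{eq:R}
\sum_{v\in R}\hat f(v)\le4k^2\rho\qquad\text{for every test $f$ of $\mu$ of depth at most }2\ell.
\end{equation}
By Theorem~\ref{thm:random}, we can fix an outcome satisfying \eqref{eq:R}, \ref{R1} and \ref{R2}. Then $R$ is $2k\rho$-thin for $\mu$, and $\nu=\mu(\,\cdot\mid R_1\times\dots\times R_k)$ is admissible.

\subsection{Building the absorbing path}

\begin{claim}\label{claim:abs}
There is a tight path $P_0$, disjoint from $R$, with the following properties.
\begin{enumerate}[label=(A\arabic*)]
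\item\label{A1} The set $A=V(P_0)\cup R$ is $O(\Lambda^{-4})$-thin for $\mu$.
\item\label{A2} For each $R'\subseteq R$, some tight path with vertex set $V(P_0)\cup R'$ has the same first and last blocks as $P_0$.
\end{enumerate}
\end{claim}

\begin{proof}
We apply the lemmas of Section~\ref{s:connect} to $\mu$, in three rounds.

First, for $v\in R$, condition the extension $(x_v,y_v)$ on consisting of $2k$ distinct vertices outside $R$. This event has probability at least $1/2$. By \eqref{eq:R} and Lemma~\ref{lem:pack}, we can fix disjoint outcomes forming an $(O(\rho),2\ell)$-sparse family.

Second, reverse the blocks $y_v$, and apply Lemma~\ref{lem:link} with $M=KJ$, $B=R$ and $t=\ell$ to the pairs $(\bar y_v,x_v)$. Put $m=2T$, so that $\ell=2m-1$. For each $v\in R$ we obtain blocks
\[
z_1=\bar y_v,\ z_2,\ \dots,\ z_{2m}=x_v,
\]
which we index modulo $2m$, writing $z_i^v$ when $v$ matters. Since $(KJ)(x,z)=K(x,\bar z)$, both $z_i\bar z_{i+1}$ and its reverse $z_{i+1}\bar z_i$ are tight paths for $1\le i\le2m-1$. So is $z_0v\bar z_1$. All these blocks form an $(O(\ell\rho),\ell)$-sparse family, and $\ell\rho=O(\Lambda^{-6})$.

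Third, order $R$, and reverse $z_1^v,\dots,z_m^v$ for each $v$. Apply Lemma~\ref{lem:link} with $M=K$, $B=R$ and $t=0$ to the pairs $(\bar z_j^v,z_{-j}^v)$ for $1\le j\le m-1$, and the pairs $(\bar z_m^v,z_0^{v'})$ where $v'$ is the successor of $v$. The resulting walks are tight paths. All blocks chosen so far are disjoint and avoid $R$, and their vertex set is $O(\ell^2\rho)$-thin.

Fix $v$. Let $Q_j$ be the path from $\bar z_j$ to $z_{-j}$, including these two blocks. Let $Q_{-j}$ be its reverse, which runs from $\bar z_{-j}$ to $z_j$. Consider
\[
z_0\,Q_{-1}Q_2Q_{-3}\cdots Q_{-(m-1)}\,\bar z_m\qquad\text{and}\qquad z_0\,v\,Q_1Q_{-2}Q_3\cdots Q_{m-1}\,\bar z_m.
\]
Each junction is one of the tight paths from the second round, so both sequences are tight paths. They have the same end blocks, and their vertex sets differ only in $v$. Let $P_0$ consist of the first of these paths for every $v\in R$, joined in order by the paths from $\bar z_m^v$ to $z_0^{v'}$. Then \ref{A1} holds, and using the second path for each $v\in R'$ gives \ref{A2}.
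\end{proof}

\subsection{Finding vertex-disjoint paths}
Put $\eta=\rho^{2k+2}$. Let $\mathcal F$ be the set of tests \emph{of $\nu$} of depth at most $\ell$, extended by zero to $\Omega(\mu)$.

\begin{claim}\label{claim:pieces}
There is a partition $\mathcal P$ of $V\setminus R$ into pieces, one of which is $P_0$, such that $\sum_{P\in\mathcal P}\hat f(P)=O(\eta)$ for all $f\in\mathcal F$.
\end{claim}

\begin{proof}
Since $\Lambda^{-4}=o(\gamma)$, Lemma~\ref{lem:flow} applies to $A$. It gives a symmetric edge measure $\mu'\le2\mu$ with uniform marginals on $W=V\setminus A$. As $A$ is thin and $\mu'\ge\mu/2$ on $W^k$, this measure is $\sqrt D$-spread.

If $f\in\mathcal F$ is built from $h_v$, then $\E_\nu f=\E_\nu h_v$, and so $\E_\mu f\le\E_\mu h_v=k/n$. Moreover, $Kf$, $K^*f$ and $\hat f/2$ are at most $k/\sqrt D$ everywhere. For positive depth this holds because $f\le k/\sqrt D$, and for depth $0$ because $f\le h_v$ and $\mu$ is $D$-spread. Recall also \eqref{eq:hat}, and note that $\sqrt D\ge\eta^{-16k}$. We may thus apply Lemma~\ref{lem:cover} to $\mu'$, with $\sqrt D$ in place of $D$, with the functions $Kf/(2k)$ and $K^*f/(2k)$ as the $\phi$, and with the functions $v\mapsto\hat f(v)/(2k)$ as the $\psi$.

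Let $\mathcal P$ consist of the resulting paths, the vertices of $U$, and $P_0$. A path with first block $x$ and last block $y$ has $\hat f(P)=(K^*f)(x)+(Kf)(y)$. So the three kinds of pieces contribute at most $4k\eta$, $4k\eta$ and $2k/\sqrt D$, respectively.
\end{proof}

\subsection{Closing the paths into a cycle}
For $P\in\mathcal P$, condition its extension on the event that $x_P$ and $y_P$ are disjoint and lie in $R_1\times\dots\times R_k$. By \ref{R1}, this event has probability at least $(\rho/2)^{2k}-2k^2/D\ge\rho^{2k+1}$. By Claim~\ref{claim:pieces}, the conditioned extensions satisfy
\[
\sum_{P\in\mathcal P}\E[f(x_P)+f(y_P)]=O(\eta\rho^{-2k-1})=O(\rho)\qquad\text{for all }f\in\mathcal F.
\]
Lemma~\ref{lem:pack}, applied to $\nu$, gives disjoint outcomes forming an $(O(\rho),\ell)$-sparse family for $\nu$. These blocks lie in $R$ and the pieces avoid $R$. Hence the sequences $x_PPy_P$ are vertex-disjoint tight paths.

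Order $\mathcal P$ cyclically. Apply Lemma~\ref{lem:link} to $\nu$ and its sweep $E_1\cdots E_k$, with $B=\emptyset$ and $t=0$, to join each $y_P$ to the block $x_{P'}$ of the next piece $P'$. All new vertices lie in $R$. We obtain a tight cycle that covers $V\setminus R$ and has $P_0$ as a segment. Let $R'$ be the set of vertices it misses. Replacing $P_0$ by the path from \ref{A2} gives a tight Hamilton cycle. This proves Theorem~\ref{thm:general}.\qed

\section{Applications}\label{s:appl}

\subsection{Resilience of random hypergraphs}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
We may assume $\eps\le1/10$. Put $d=pn$ and $m=n-k+2$. Implicit constants may depend on $k$ and $\eps$. In $G^{(k)}(n,p)$, the link of a $(k-2)$-set is a copy of $G(m,p)$. By Theorems~\ref{thm:freedman} and~\ref{thm:matrix}, with probability $1-o(1)$ each of these links has maximum degree at most $2d$, and its adjacency matrix is within $o(d)$ of $p\one\one^{\mathsf T}$ in operator norm. We use only these two properties.

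Let $H$ be a subhypergraph as in the theorem, and let $L$ be the link in $H$ of a $(k-2)$-set $S$. Complements are taken in $V\setminus S$. If $|Z|\le2|X|$ and $|Z|\le(1+\eps)m/2$, then
\begin{equation}\label{eq:dirac}
e_L(X,Z^c)\ge(1/2+\eps)d|X|-p|X||Z|-o(d)|X|\ge\eps d|X|/3.
\end{equation}

\emph{The gap.} Consider a set of vertices of the bipartite double cover of $L$. Replacing it by its complement if necessary, it has parts $X$ and $Z$ with $|X|+|Z|\le m$ and, say, $|Z|\le|X|$. So \eqref{eq:dirac} shows that the double cover has conductance $\Omega(1)$. The links of smaller sets are complete graphs whose weights differ by a factor of at most $4$, so the same holds for them. The eigenvalues of a double cover are those of the graph and their negatives. By Cheeger's inequality and Lemma~\ref{lem:links}, $H$ has spectral gap $\Omega(1)$.

\medskip
\emph{The weights.} We find a doubly stochastic matrix $w_S$ whose entries are $\Theta(1/d)$ on adjacent pairs of $L$ and zero elsewhere. First give each ordered adjacent pair weight $\eps/(8d)$. Row $v$ and column $v$ then need a further $b(v)\in[1-\eps/4,1]$. By the max-flow min-cut theorem, this can be supplied with at most $3/(\eps d)$ per pair provided that
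\[
b(X)-b(Z)\le\frac3{\eps d}\,e_L(X,Z^c)\qquad\text{for all }X,Z.
\]
The condition is unchanged when $(X,Z)$ is replaced by $(Z^c,X^c)$. So we may assume that $b(X)+b(Z)\le b(V\setminus S)\le m$, and also that $b(Z)<b(X)$. Then \eqref{eq:dirac} applies and gives the condition.

Now choose an ordered $(k-2)$-set $S$ uniformly, append a pair $(u,v)$ with probability $w_S(u,v)/m$, and permute the $k$ coordinates at random. This gives a symmetric edge measure with uniform marginals in which every block of $H$ has mass $\Theta(1/(dn^{k-1}))$. By \ref{F2}, it has gap $\Omega(1)$ and is $\Omega(d)$-spread. Theorem~\ref{thm:general} applies.
\end{proof}

\subsection{Powers of Hamilton cycles}
Let $G$ be an $(n,d,\lambda)$-graph with adjacency matrix $A_G$, and let $p=d/n$. Write $N(S)$ for the common neighborhood of $S$, with $N(\emptyset)=V$. Since $\|A_G-p\one\one^{\mathsf T}\|\le\lambda$, all $Y,Z\subseteq V$ satisfy
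\begin{equation}\label{eq:eml}
\sum_v\big(|N(v)\cap Y|-p|Y|\big)^2\le\lambda^2|Y|,\qquad e(Y,Z)\le p|Y||Z|+\lambda\sqrt{|Y||Z|}.
\end{equation}
A \emph{$\delta$-complex} is a nonempty family $\cX$ of cliques of size at most $r+1$, closed under taking subsets, with the following property. Each $Q\in\cX$ of size $j\le r$ has $|N(Q)|\le(1+\delta)p^jn$, and $Q+v\in\cX$ for at least $(1-\delta)p^jn$ vertices $v\in N(Q)$. Taking $Q=\emptyset$ shows that $\cX$ has at least $(1-\delta)n$ vertices.

\begin{lem}\label{lem:complex}
Let $\delta$ be small and $n$ large in terms of $r$, and let $\lambda\le\delta p^rn$. Then the vertex set of any $\delta$-complex $\cX$ is spanned by the $r$th power of a cycle in $G$.
\end{lem}

\begin{proof}
Let $H$ be the $(r+1)$-graph formed by the largest members of $\cX$, on the vertices of $\cX$. Implicit constants depend only on $r$. Each $j$-set in $\cX$ lies in $(1\pm O(\delta))t_j$ edges, where $t_j=\prod_{i=j}^r(p^in)/(r+1-j)!$. If $p\le1/2$, the trace of $A_G^2$ gives $\lambda^2\ge d/2$, so $p^rn\ge\sqrt{pn}$ and hence $p^rn\ge n^{1/3}$. The last bound also holds if $p>1/2$. Thus $\delta^+(H)\ge n^{1/3}/2$.

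Let $S\in\cX$ have size $j\le r-1$, and let its link have vertex set $L$ and weight matrix $t_{j+2}B$. Each $u\in L$ has at most $(1+\delta)p^{j+1}n$ neighbors in $G[L]$. At least $(1-\delta)p^{j+1}n$ of them are neighbors in the link, and the corresponding entries of $B$ are $1\pm O(\delta)$. So the symmetric matrix $B-A_{G[L]}$ has absolute row sums $O(\delta)p^{j+1}n$. It follows that $\|B-p\one\one^{\mathsf T}\|=O(\delta)p^{j+1}n$, which bounds the second singular value of $B$. The row sums of $B$ are $(1\pm O(\delta))p^{j+1}n$, so the normalized link has second singular value $O(\delta)\le1/2$.

By Lemma~\ref{lem:links}, $H$ has spectral gap at least $4^{-r}$. Its degrees are $(1\pm O(\delta))t_1$, so Theorem~\ref{thm:general} applies to the uniform measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
We may assume that $\delta$ is small. Put $\beta=4^{-r}\delta$. Implicit constants depend on $r$ and $\delta$, but not on $\eps$. Call a set $S$ \emph{normal} if $|N(S)|=(1\pm\beta)^{|S|}p^{|S|}n$. Let $\cX_0$ consist of the cliques of size at most $r+1$ all of whose subsets of size at most $r$ are normal. It contains every single vertex. For $Q\in\cX_0$ with $|Q|\le r$, put $Z(Q)=\{v\in N(Q):Q+v\notin\cX_0\}$.

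If $v\in Z(Q)$, then $S+v$ is not normal for some $S\subseteq Q$ with $|S|\le r-1$. Thus $|N(v)\cap N(S)|$ differs from $p|N(S)|$ by more than $\beta p|N(S)|$. By \eqref{eq:eml},
\begin{equation}\label{eq:Z}
|Z(Q)|=O\big(\lambda^2/(p^{r+1}n)\big).
\end{equation}
In case (a) this is at most $\beta p^rn$. Then $\cX_0$ is a $\delta$-complex, and Lemma~\ref{lem:complex} proves (a).

For (b) it suffices to find one $\delta$-complex. Indeed, the union of all $\delta$-complexes is then a $\delta$-complex invariant under automorphisms, so it is spanning if $G$ is vertex-transitive. We obtain one by pruning $\cX_0$.

\medskip
\emph{Initial losses.} Put $c_j=n^jp^{j(j-1)/2}$, so that $c_{j+1}=c_jp^jn$. Each $i$-set in $\cX_0$ lies in $O(c_j/c_i)$ members of $\cX_0$ of size $j$. By \eqref{eq:Z}, $|Z(Q)|=O(\eps^2p^{r-1}n)$, which is at most $\beta p^{|Q|}n$ if $|Q|<r$. If $|Q|=r$, then each $v\in Z(Q)$ lies in $Z(Q')$ for an $(r-1)$-subset $Q'$ of $Q$. Summing over members of $\cX_0$ and using \eqref{eq:eml},
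\[
\sum_{|Q|=r}|Z(Q)|\le\sum_{|Q'|=r-1}e\big(Z(Q'),N(Q')\big)=O(c_{r-1}\eps^2p^{2r-1}n^2)=O(\eps^2c_rp^rn).
\]
So $O(\eps^2c_r)$ sets $Q$ of size $r$ have $|Z(Q)|>\beta p^rn$. We \emph{mark} them.

\medskip
\emph{Pruning.} A member of $\cX_0$ is \emph{live} if it contains no marked set. For $S\subseteq Q$, put
\[
Y(S,Q)=\{v\in N(Q):Q+v\in\cX_0\text{ and $S+v$ is marked}\}.
\]
While some live $Q$ with $|Q|\le r$ has a subset $S$ with $|Y(S,Q)|>2^{|Q\setminus S|}\beta p^{|Q|}n$, choose such a pair with $|Q|$ smallest and mark $Q$. At the end, consider a live $Q$ of size $j\le r$. If $v\in N(Q)$ and $Q+v$ is not live, then $v$ lies in $Z(Q)$ or in some $Y(S,Q)$. There are at most $(1+3^r)\beta p^jn$ such $v$. So the live sets form a $\delta$-complex, provided that $\emptyset$ is never marked.

Let $b_jc_j$ be the final number of marked $j$-sets, so that $b_{r+1}=0$, and let $b=\sum_jb_j$. Consider the steps with $|Q|=j$. If $S=Q$, then $Q$ lies in more than $\beta p^jn$ marked $(j+1)$-sets. There are $O(b_{j+1}c_j)$ such steps.

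Otherwise, pick $u\in Q\setminus S$ and charge the step to $(S,Q')$, where $Q'=Q\setminus\{u\}$. Fix a charged pair $(S,Q')$, and let $Y$ be the set $Y(S,Q')$ just before the last step charged to it. By minimality, $|Y|\le2^{|Q'\setminus S|}\beta p^{j-1}n$. At each step charged to this pair we have $Y(S,Q'+u)\subseteq Y\cap N(u)$, so $|N(u)\cap Y|-p|Y|>\beta p^jn$. By \eqref{eq:eml}, the pair is charged $O(\eps^2|Y|)$ times. Each $v\in Y$ gives a marked set $S+v$ inside a $j$-set $Q'+v\in\cX_0$. Hence the sizes $|Y|$ sum to $O(\sum_{i\le j}b_ic_i\cdot c_j/c_i)=O(bc_j)$ over all pairs.

Altogether $b_j=O(b_{j+1}+\eps^2(1+b))$ for $0\le j\le r$. Downward induction gives $b=O(\eps^2(1+b))$, so $b<1$ for small $\eps$. As $c_0=1$, the empty set is not marked.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By \cite{Al} for $r=2$ and \cite{HIV} for $r=3$, there are arbitrarily large $K_{r+1}$-free $(m,\Delta,O(\sqrt\Delta))$-graphs $F$ with $p_0:=\Delta/m=\Theta(m^{-1/(2r-1)})$. Choose an odd $t$ such that $d=(t+1)\Delta$ lies in $[m/4,m/2]$. Put $W=V(F)$ and $Z=W\times[t]$.

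Define a graph $G_0$ on $W\cup Z$ as follows. On $W$, place $F$. Join each $(w,i)\in Z$ to $N_F(w)\subseteq W$. On $Z$, place a $t\Delta$-regular graph whose nontrivial eigenvalues are $O(\sqrt d)$ in absolute value. Such a graph exists by Tikhomirov and Youssef \cite{TY}, who proved this bound for random regular graphs whose degree lies between a fixed power of the order and half the order. The graph $G_0$ is $d$-regular. The blocks of $A_{G_0}-p_0\one\one^{\mathsf T}$ indexed by $W\times W$, $W\times Z$ and $Z\times Z$ have norms $O(\sqrt\Delta)$, $O(\sqrt{t\Delta})$ and $O(\sqrt d)$.

A maximal matching of $F$ has at least $m/4\ge d/2$ edges. Delete $d/2$ of them, and join their endpoints to a new vertex $v$. The resulting graph $G$ is $d$-regular on $n=(t+1)m+1$ vertices. The change has norm at most $\sqrt d+1$, so $A_G$ is within $O(\sqrt d)$ of a matrix of rank one, and $\lambda=O(\sqrt d)$. Also $p=\Theta(p_0)$ and $n=\Theta(m/p_0)=\Theta(p^{-2r})$, whence $\sqrt d=\Theta(p^{r+1/2}n)$.

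Suppose that $G$ contains the $r$th power of a Hamilton cycle. The $r$ vertices following $v$ lie in $W$, form a clique, and are all adjacent to the next vertex $u\ne v$. But $N_G(u)\cap W\subseteq N_F(w)$ for some $w\in W$. This gives a copy of $K_{r+1}$ in $F$, a contradiction.
\end{proof}

\appendix
\section{Probabilistic and spectral background}

We apply the first inequality both to martingales and to sums of independent bounded variables.

\begin{thm}[Freedman \cite{Fr}]\label{thm:freedman}
Let $(M_i)$ be a martingale with $M_0=0$ and increments of absolute value at most $b$, whose conditional variances always sum to at most $s$. Then, for $t>0$,
\[
\PP\big[\max_i|M_i|\ge t\big]\le2\exp\left(-\frac{t^2}{2s+2bt/3}\right).
\]
\end{thm}

\begin{thm}[Matrix Chernoff and Bernstein inequalities \cite{Tr}]\label{thm:matrix}
Let $X$ be a finite sum of independent symmetric $N\times N$ random matrices $X_i$ with $\|X_i\|\le b$. If each $X_i$ is positive semidefinite and $\lambda_{\min}(\E X)\ge a$, then $\PP[\lambda_{\min}(X)\le a/2]\le Ne^{-a/(8b)}$. If each $X_i$ has mean zero and $\|\E X^2\|\le s$, then $\PP[\|X\|\ge t]\le2N\exp(-t^2/(2s+2bt/3))$ for $t>0$.
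\end{thm}

\begin{thm}[Local lemma; see \cite{HSS}]\label{thm:lll}
Let $\mathcal B$ be a finite family of events determined by independent random variables. For an event $Z$ determined by some of these variables, let $\Gamma(Z)$ consist of the members of $\mathcal B$ that share a variable with $Z$. Suppose that weights $w(B)\in[0,1)$ satisfy $\PP[B]\le w(B)\prod_{B'\in\Gamma(B)}(1-w(B'))$ for all $B\in\mathcal B$. Then with positive probability no member of $\mathcal B$ occurs, and for every $Z$,
\[
\PP[Z\mid\text{no member of $\mathcal B$ occurs}]\le\PP[Z]\prod_{B\in\Gamma(Z)}(1-w(B))^{-1}.
\]
\end{thm}

\begin{thm}[Cheeger's inequality; see \cite{Ch}]
Suppose that a weighted graph has conductance at least $\varphi$, meaning that the weight of every cut is at least $\varphi$ times the smaller of the degree sums of its two sides. Then the second largest eigenvalue of its normalized adjacency matrix is at most $1-\varphi^2/2$.
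\end{thm}

\end{document}
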